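\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\hgt}{\mathfrak h}
\newcommand{\grE}{\mathfrak E}
\newcommand{\grT}{\mathfrak T}
\DeclareMathOperator{\mes}{mes}

\begin{document}
\title{Five squares of sums of three cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11P05, 11P55, 11L15}
\keywords{Waring's problem, Hardy--Littlewood method, smooth Weyl sums.}

\begin{abstract}
We prove the asymptotic formula for the number of representations of a large integer as a sum of five squares of sums of three positive cubes, counted with multiplicities, when two cubes in each triple are smooth. Five is the least possible number of summands, and the published form of this formula requires $36$. With no smoothness condition we need nine summands.
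\end{abstract}
\maketitle

\section{Introduction}

Let $\mathcal C$ be the set of sums of three positive cubes. One expects $\mathcal C$ to have positive density, and Hooley \cite{Hoo} and Heath-Brown \cite{HB} showed that it has $X^{1-\eps}$ elements up to $X$ under hypotheses on Hasse--Weil $L$-functions. The best unconditional exponent in the literature is Wooley's $0.91709477$ \cite{Woo15}; see Maynard \cite{May} for a survey. In an additive problem one must therefore allow for the possibility that $\mathcal C$ is sparse by a power of $X$, and this usually costs many variables.

Pliego \cite{Pl1} studied Waring's problem for $k$-th powers of elements of $\mathcal C$, and obtained asymptotic formulae with $9k^2-k+2$ summands. The linear bounds of Chow and Dietmann \cite{CD} and Davidson \cite{Dav}, inserted in the argument of \cite[\S4]{Pl1}, now show that $O(k)$ summands suffice for solubility. That argument relies on the elements $3x^3$ and gives no asymptotic formula for Pliego's counting functions. For squares, Pliego proved solubility with eight summands \cite{Pl2}, and with four for almost all integers \cite{Pl3}. Our purpose is to show that for squares the possible sparseness of $\mathcal C$ costs nothing, even in the asymptotic formula.

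Let $n$ be large, and put $X=n^{1/2}$ and $P=X^{1/3}$. Write $\mathcal A(Y,y)$ for the set of positive integers up to $Y$ with no prime factor exceeding $y$. Let $r_3(x)$ count the solutions of $x=x_1^3+x_2^3+x_3^3$ with $1\le x_i\le P$, and let $s_3(x)$ count those with $x_1,x_2\in\mathcal A(P,P^\eta)$. As in \cite{Pl1}, define
$$R(n)=\sum_{y_1^2+\dots+y_s^2=n}r_3(y_1)\cdots r_3(y_s),\qquad
R_\eta(n)=\sum_{y_1^2+\dots+y_s^2=n}s_3(y_1)\cdots s_3(y_s),$$
and let $r(n)$ be the number of solutions of $y_1^2+\dots+y_s^2=n$ with $y_i\in\mathcal C$. The singular series is
$$\mathfrak S(n)=\sum_{q=1}^\infty\sum_{\substack{a=1\\(a,q)=1}}^q
\Big(q^{-3}\sum_{1\le x_1,x_2,x_3\le q}e\big(a(x_1^3+x_2^3+x_3^3)^2/q\big)\Big)^se(-an/q).$$
We write $\rho$ for Dickman's function and put $C_s=\Gamma(4/3)^{3s}\Gamma(3/2)^s\Gamma(s/2)^{-1}$.

\begin{thm}\label{thm1}
Let $s\ge5$ and let $\eta>0$ be sufficiently small. Then for some $\delta>0$ one has
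$$R_\eta(n)=C_s\rho(1/\eta)^{2s}\mathfrak S(n)n^{s/2-1}+O\big(n^{s/2-1}(\log n)^{-\delta}\big),$$
where $\mathfrak S(n)\gg1$.
\end{thm}

This is the case $k=2$ of \cite[Theorem 1.2]{Pl1}, where $s\ge36$ is required. The conclusion is false for $s=4$, since no odd power of $2$ is a sum of four positive squares. Without smooth variables we obtain the following result, for which the appendix of \cite{Pl1} needs $24$ summands.

\begin{thm}\label{thm2}
Let $s\ge9$. Then $R(n)=C_s\mathfrak S(n)n^{s/2-1}+O(n^{s/2-1-\delta})$ for some $\delta>0$.
\end{thm}

We can also remove the multiplicities. In \cite[Theorem 1.3]{Pl1} the next bound is proved for $s\ge37$ with $\nu=0.08290523$.

\begin{thm}\label{thm3}
Let $s\ge6$ and $\nu>(3+\sqrt{17})/108=0.06595\ldots$. Then $r(n)\gg n^{(1-\nu)s/2-1}$.
\end{thm}

The method is specific to squares. It does not reach five summands for $R(n)$, and it leaves the density of $\mathcal C$ open.

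We briefly describe the proof of Theorem \ref{thm1}. Put
$$g(\alpha)=\sum_xs_3(x)e(\alpha x^2),\qquad f(\alpha)=\sum_xr_3(x)e(\alpha x^2).$$
If $\sum s_3(x)^2=XK$, then the standard bound for the fourth moment of $g$ loses a factor $K^2$. Our pointwise estimate saves only $P^{1/4}$ in the fifth variable, which is not enough with the available bounds for $K$. We therefore split $s_3$ according to the size of its Fourier transform. When $\alpha$ is near $a/q$, the Fourier transform of $x\mapsto e(\alpha x^2)$ lives on a set of the shape $\|q\theta\|\le1/U$. Many large values of $g$ thus force a set of large values of cubic Weyl sums to concentrate on many such sets. We rule this out by the Hal\'asz--Montgomery method \cite{Mon}, using that a non-zero integer is a difference of two cubes in few ways. The argument needs square-root cancellation for smooth cubic Weyl sums beyond the fifth moment, and we prove it up to the moment $1+\sqrt{17}$.

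Section \ref{sec2} contains the estimates for cubic Weyl sums, and Section \ref{sec3} the pointwise bound. The large values of $g$ are treated in Section \ref{sec4}. Theorems \ref{thm1} and \ref{thm2} are deduced in Section \ref{sec5}, and Theorem \ref{thm3} in Section \ref{sec6}.

\emph{Notation}. We write $e(x)=\exp(2\pi ix)$, and $\|x\|$ for the distance to the nearest integer. Integrals without limits are over $[0,1)$. A statement involving $\eps$ holds for each small $\eps>0$, provided that $\eta$ is small in terms of $\eps$ and $P$ is large. The value of $\eps$ may change by a bounded factor from one line to the next. If $q_3$ is the largest integer whose cube divides $q$, we put $\omega(q)=q_3/q$.

For $Z\ge1$ define the height $\hgt_Z(\alpha)=\min_{q\ge1}(q+Z\|q\alpha\|)$. It is at most $2Z^{1/2}$, and a minimising $q$ gives $\alpha=a/q+\beta$ with $(a,q)=1$ and $\hgt_Z(\alpha)=q(1+Z|\beta|)$. Dirichlet's theorem also provides a reduced fraction $a'/q'$ with $|\alpha-a'/q'|\le q'^{-2}$ and $\hgt_Z(\alpha)/2\le q'\le2Z/\hgt_Z(\alpha)$. Hence, when $N,Y\ge1$ and $NY\ll Z$, the usual spacing argument gives
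\begin{equation}\label{minsum}
\sum_{1\le v\le N}\min(Y,\|v\alpha\|^{-1})\ll\big(Z/\hgt_Z(\alpha)+N+Y\big)\log(2Z).
\end{equation}
Finally, if $(a,q)=1$ and $\tau=1+Y^3|\gamma-a/q|$, then \cite[Theorem 4.1 and Lemmata 4.3--4.6]{Vau} give
\begin{equation}\label{vaughan}
\sum_{x\le Y}e(\gamma x^3)\ll q^\eps\big(Y\omega(q)^{1/2}\tau^{-1/3}+(q\tau)^{1/2}\big).
\end{equation}

\section{Large values of cubic Weyl sums}\label{sec2}

Put $V=P^\eta$ and $t=1+\sqrt{17}$, so that $t^2=2t+16$, and let
$$u(\theta)=\sum_{x\le P}e(\theta x^3),\qquad h(\theta)=\sum_{x\in\mathcal A(P,V)}e(\theta x^3).$$
For powers of two $A,B\ge1$, let $\grE(A,B)$ be the set of $\theta\in[0,1)$ with
$$A\le\max(1,P^{-1/2}|u(\theta)|)<2A,\qquad B\le\max(1,P^{-1/2}|h(\theta)|)<2B.$$
These sets partition $[0,1)$, and $O(\log^2P)$ of them are non-empty.

\begin{prop}\label{cubic}
Let $\mu=\mes\grE(A,B)$ and $K=A^2B^4\mu$, and suppose that $K\ge P^{1/10}$. Then
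\begin{gather}
K\ll P^\eps B,\qquad K\ll P^\eps(AB^2)^{3/10},\label{c1}\\
K\ll P^{(t+2)/36+\eps},\qquad A^8B^{14}\mu^3\ll P^{(7t+18)/36+\eps}.\label{c2}
\end{gather}
\end{prop}

The factorisation and differencing below are Vaughan's \cite{Vau89}, and their use for fractional moments is due to Wooley \cite{Woo95}. From Chow and Dietmann \cite{CD} we take the idea of working with large values on the fibres of $\theta\mapsto m^3\theta$, and of removing the terms that share a factor with $m$ by passing to a subsum. The extra gain comes from using different H\"older exponents where the differenced sum is small and where it is large.

Until the proof of Proposition \ref{cubic} we regard $P\ge1$ and $V\ge2$ as independent. We write $F\lesssim G$ if for each $\eps>0$ there is a constant $C$ with $F\ll V^CP^\eps G$. Define
$$H(\theta;P)=\max_{Y\le P,\ 1\le y\le V}\Big|\sum_{x\in\mathcal A(Y,y)}e(\theta x^3)\Big|.$$
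Detecting the condition $x\le Y$ by orthogonality, we have
\begin{equation}\label{complete}
H(\theta;P)\le\sum_{y\le V}\int\Big|\sum_{x\in\mathcal A(P,y)}e(\theta x^3+\gamma x)\Big|\min(P,\|\gamma\|^{-1})\,d\gamma.
\end{equation}
Hua's lemma \cite[Lemma 2.5]{Vau} therefore gives $\int H^4\lesssim P^2$ and $\int H^8\lesssim P^5$. We call $p$ \emph{admissible} if $\int H(\theta;P)^p\,d\theta\lesssim P^{p/2}$. Thus $4$ is admissible.

Let $1\le M\le P$. Given $x\in\mathcal A(Y,y)$ with $x>M$, multiply its prime factors in decreasing order until the product $m$ first exceeds $M$. For each $m$ that arises, the cofactor runs over $\mathcal A(Y/m,y')$, where $y'$ is the least prime factor of $m$. Hence
\begin{equation}\label{factor}
H(\theta;P)\le M+\sum_{M<m\le\min(P,MV)}H(m^3\theta;P/M).
\end{equation}

Now fix complex numbers $b_x$ with $|b_x|\le1$, and put
$$u_l(\theta)=\sum_{x\le P/l}b_{lx}e(\theta l^3x^3),\qquad
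w_{l,m}(\xi)=\sum_{z\bmod m^3}\Big|\sum_{\substack{x\le P/l\\x\equiv z\ (m^3)}}b_{lx}e(\xi x^3/m^3)\Big|^2.$$
The function $w_{l,m}$ has period $1$. Fix a small $\delta>0$, and let $\grT_l$ be the set of $\theta$ for which $l$ is the least positive integer maximising $l^\delta|u_l(\theta)|$. The sets $\grT_l$ with $l\le P$ partition $[0,1)$, and $|u_1|\le P^\delta|u_l|$ on $\grT_l$. We may suppose that $P$ is large in terms of $\delta$, since Lemmata \ref{step} and \ref{classical} below are trivial for bounded $P$.

\begin{lem}\label{fibre}
Let $l=jl_1$, let $m\le P$ be coprime to $l_1$, and let $\phi\ge0$ be measurable with period $1$. Then
$$\int_{\grT_l}|u_l(\theta)|^2\phi(j^3m^3\theta)\,d\theta\ll P^{3\delta}\int w_{l,m}(l_1^3\beta)\phi(\beta)\,d\beta.$$
\end{lem}

\begin{proof}
Let $u^\flat$ be the part of $u_l$ with $(x,m)\le P^\delta$. By M\"obius inversion, $u_l-u^\flat$ is a sum of $O(P^\eps)$ terms $\pm u_{lv}$ with $v\mid m$ and $v>P^\delta$. On $\grT_l$ each term is at most $P^{-\delta^2}|u_l|$ in modulus, and so $|u_l|\le2|u^\flat|$ there.

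Replace $u_l$ by $u^\flat$, extend the integral to $[0,1)$, and write $\theta=(\beta+v)/(jm)^3$. As $(l_1,m)=1$, the mean of $|u^\flat|^2$ over $v$ modulo $(jm)^3$ is
$$\sum_{z\bmod m^3}\Big|\sum_{\substack{x\le P/l,\ (x,m)\le P^\delta\\x^3\equiv z\ (m^3)}}b_{lx}e(l_1^3\beta x^3/m^3)\Big|^2.$$
The residue $z$ determines $d=(x,m)$. It confines $x/d$ to $O(m^\eps)$ classes modulo $(m/d)^3$, and hence $x$ to $O(m^\eps d^2)=O(P^{3\delta})$ classes modulo $m^3$. Apply Cauchy's inequality over these classes, and restore the missing classes by positivity.
\end{proof}

Both applications of this lemma begin in the same way. Let $1\le B\le P^{1/2}$ and $1\le M\le BP^{1/2}/2$. For $j\mid l$ put $l_1=l/j$, $Y=P/l$, $N=M/j$ and
$$\mathcal M=\{m:\ M<jm\le\min(P,MV),\ (m,l_1)=1\},\qquad
\Psi(\beta)=\frac{N\,H(\beta;P/M)}{BP^{1/2}}.$$
Then $|\mathcal M|\le NV$, and for admissible $p$ we have
\begin{equation}\label{psi}
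\int\Psi^p\lesssim\big(M^{1/2}/(Bj)\big)^p.
\end{equation}
Suppose that $\theta\in\grT_l$ and $H(\theta;P)\ge BP^{1/2}$. Sorting the terms of \eqref{factor} by their greatest common divisor with $l$, we find a divisor $j$ of $l$ for which
\begin{equation}\label{large}
N^{-1}\sum_{m\in\mathcal M}\Psi(j^3m^3\theta)\gtrsim1.
\end{equation}
Assign each such $\theta$ to a divisor $j$ maximising the left side, and let $\grT_{l,j}$ be the resulting sets.

\begin{lem}\label{step}
If $4\le p\le8$ is admissible and $B\ge1$, then
$$\int_{H(\theta;P)\ge BP^{1/2}}|u_1(\theta)|^2\,d\theta\lesssim PB^{-8p/(8+p)}.$$
Moreover, $t$ is admissible.
\end{lem}

\begin{proof}
We may suppose that $B\le P^{1/2}$. Take $M=B^{2p/(8+p)}$, so that \eqref{psi} reads $\int\Psi^p\lesssim M^{-4}j^{-p}$. Separating the diagonal terms gives
$$\sum_{m\in\mathcal M}w_{l,m}(l_1^3\beta)\le NVY+|F(\beta)|,$$
where $F$ is a sum over triples $(m,x,x')$ with $m\in\mathcal M$, $x,x'\le Y$ and $x-x'=vm^3\ne0$. There are $O(Y^2N^{-2})$ such triples. The frequency attached to a triple is $l_1^3v(x^2+xx'+x'^2)$. By the divisor bound it determines $v,x,x'$, and hence $m$, up to $O(P^\eps)$ choices. Therefore $\int|F|^2\lesssim Y^2N^{-2}$.

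Put $\phi=\Psi^p$ where $|F|\le NY$, and $\phi=\Psi^{p/2}$ elsewhere. At least half of the sum in \eqref{large} comes from one of these two sets. H\"older's inequality thus gives $N^{-1}\sum_m\phi(j^3m^3\theta)\gtrsim1$ on $\grT_{l,j}$. By Lemma \ref{fibre} and Schwarz's inequality,
\begin{align*}
\int_{\grT_{l,j}}|u_l|^2&\lesssim P^{3\delta}N^{-1}\Big(NY\int\Psi^p+\int|F|\Psi^{p/2}\Big)\\
&\lesssim P^{3\delta}YM^{-4}\big(j^{-p}+j^{2-p/2}\big)\ll P^{3\delta}YM^{-4}.
\end{align*}
Summing over $j\mid l$ and $l\le P$ gives the bound $P^{1+5\delta}M^{-4}$ for the integral in the lemma. As $\delta$ is arbitrary, the first assertion follows.

By \eqref{complete}, the same bound holds with $H(\theta;P)$ in place of $u_1(\theta)$. A dyadic sum over $B$ then shows that $2+8p/(8+p)$ is admissible. Starting from $4$, the iterates of this map increase to its fixed point $t$. Since $H\le P$, the limit is admissible too.
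\end{proof}

The next lemma uses the choice $M=P^{1/6}$, which goes back to Vaughan \cite{Vau85}.

\begin{lem}\label{classical}
For $A,B\ge1$, the set on which $|u(\theta)|\ge AP^{1/2}$ and $H(\theta;P)\ge BP^{1/2}$ has measure
$$\lesssim A^{-2}B^{-4}+A^{-3}B^{-t}P^{(t+3)/12}.$$
\end{lem}

\begin{proof}
Take $b_x=1$, and let $\theta\in\grT_l$ lie in the set. Put $Y=P/l$ and $\gamma=l^3\theta$, and write $\hgt_{Y^3}(\gamma)=q\tau$ with $q$ minimising. By \eqref{vaughan},
$$AP^{1/2-\delta}\le|u_l(\theta)|\ll P^\eps\big(u_l^*(\gamma)+(q\tau)^{1/2}\big),\qquad u_l^*(\gamma)=Y\omega(q)^{1/2}\tau^{-1/3}.$$

Consider first the $\theta$ with $u_l^*(\gamma)\ge(q\tau)^{1/2}$. We have $\int(u_l^*)^4\ll Y\sum_{q\le2Y^{3/2}}q\omega(q)^2\lesssim Y$. On summing over $l$, we see that these $\theta$ have measure $\lesssim P^{4\delta-1}A^{-4}$. By the eighth moment of $H$ their measure is also $\lesssim PB^{-8}$. The geometric mean of these bounds is $P^{2\delta}A^{-2}B^{-4}$.

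For the other $\theta$ we have $A^2P^{1-3\delta}\le q\tau\le2P^{3/2}$. Take $M=P^{1/6}$, and suppose that $\theta\in\grT_{l,j}$ and $m\in\mathcal M$. Put $\beta=j^3m^3\theta$ and $\xi=l_1^3\beta=m^3\gamma$. We claim that
\begin{equation}\label{wbound}
w_{l,m}(l_1^3\beta)\lesssim Yj^3P^{1/4+2\delta}A^{-1}.
\end{equation}
Let $L=Y/m^3$. If $L<1$ then $w_{l,m}\le Y$, which suffices. Otherwise put $Z=LY^2$. The definition of the height gives $\hgt_Z(\xi)\ge q\tau/m^3$. Also
$$w_{l,m}(\xi)\le Y+2\sum_{v\le L}\Big|\sum_{x\le Y-vm^3}e\big(3\xi v(x^2+vm^3x)\big)\Big|.$$
By Weyl differencing and \eqref{minsum}, the sum over $v$ of the squared moduli of the inner sums is $\lesssim LY+Z/\hgt_Z(\xi)$. Cauchy's inequality now yields
$$Y^{-1}w_{l,m}(\xi)\lesssim1+P^{1/2}m^{-3}+Pm^{-3/2}(q\tau)^{-1/2}\ll j^3P^{3/4}(q\tau)^{-1/2},$$
since $m>P^{1/6}/j$. This proves \eqref{wbound}.

For each $m$, apply Lemma \ref{fibre} with $\phi=\Psi^t$ on the set of $\beta$ satisfying \eqref{wbound}, and $\phi=0$ elsewhere. By \eqref{large}, H\"older's inequality and \eqref{psi}, the integral of $|u_l|^2$ over the relevant part of $\grT_{l,j}$ is
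$$\lesssim P^{1/4+5\delta}Yj^3A^{-1}\big(P^{1/12}/(Bj)\big)^t.$$
Sum over $j$ and $l$, divide by $A^2P^{1-2\delta}$, and recall that $\delta$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cubic}]
If $A=1$ or $B=1$ then $K\ll P^\eps$, by the fourth moment of $h$ or the second moment of $u$. So $A,B>1$. Since $8t/(8+t)=t-2$, Lemmata \ref{step} and \ref{classical} give
$$B^t\mu\ll P^\eps,\qquad A^2B^{t-2}\mu\ll P^\eps,\qquad A^3B^t\mu\ll P^{(t+3)/12+\eps}.$$
In the last bound we used $K\ge P^{1/10}$ to discard the term $A^{-2}B^{-4}$. The second bound gives $K\ll P^\eps B^{6-t}\le P^\eps B$. Next raise the three bounds to the following non-negative powers and multiply them:
$$\Big(1-\frac t6,\ \frac t6,\ 0\Big),\qquad\Big(1-\frac t6,\ \frac t2-2,\ 2-\frac t3\Big),\qquad\Big(\frac83-\frac t2,\ \frac{3t}2-7,\ \frac{22}3-t\Big).$$
The first choice gives $K\ll P^\eps(AB^2)^{2-t/3}$, and $2-t/3<3/10$. The other two give \eqref{c2}, because $(6-t)(t+3)=t+2$ and $(22-3t)(t+3)=7t+18$.
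\end{proof}

\section{A Weyl-type estimate}\label{sec3}

From now on we write $\hgt(\alpha)=\hgt_{X^2}(\alpha)$. We choose a minimising $q$ and put
\begin{equation}\label{approx}
\alpha=a/q+\beta,\qquad\tau=1+X^2|\beta|,\qquad\text{so that}\quad q\tau=\hgt(\alpha)\le2X.
\end{equation}

\begin{lem}\label{count}
For every positive integer $r$ one has
$$\sum_{\substack{x,x'\le P\\r\mid x^3-x'^3}}\big(1+X|\beta||x^3-x'^3|\big)^{-2/3}\ll(r\tau)^\eps\big(P+P^2\omega(r)\tau^{-2/3}\big).$$
\end{lem}

\begin{proof}
We first count the pairs with $|x^3-x'^3|\le\sigma X$, where $0<\sigma\le1$. Fix $d=(x^3,r)$, and let $d_0$ be the least positive integer with $d\mid d_0^3$. Then $d_0\mid x$. Working at each prime, one finds that $x$ confines $x'$ to $O(r^\eps)$ classes modulo $d_0r/d$, and that $d/(rd_0^2)\le\omega(r)$. Moreover
$$|x-x'|\le\min(\sigma Xx^{-2},\sigma^{1/3}P).$$
The right side is non-increasing in $x$, and its sum over the positive multiples of $d_0$ is $O(\sigma^{2/3}P^2/d_0)$. The number of pairs is therefore $O\big(r^\eps(P+P^2\omega(r)\sigma^{2/3})\big)$. Now sum over dyadic values of $\sigma$ between $1/\tau$ and $1$, with the weight $(\sigma\tau)^{-2/3}$.
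\end{proof}

\begin{prop}\label{weyl}
In the notation \eqref{approx}, one has
$$|g(\alpha)|+|f(\alpha)|\ll X(q\tau)^\eps\omega(q)^{1/2}\tau^{-1/3}+XP^{\eps-1/4}.$$
\end{prop}

\begin{proof}
Both sums have the shape $G=\sum_{x,y,z\le P}c_{y,z}e(\alpha(x^3+y^3+z^3)^2)$ with $|c_{y,z}|\le1$.

Suppose first that $q\tau\le P^{3/2}$. Cauchy's inequality in $(y,z)$ gives
$$|G|^2\le P^2\sum_{x,x'\le P}|u(2\alpha v)|^2,\qquad v=x^3-x'^3.$$
If $r=(q,v)$, then \eqref{vaughan} shows that
$$|u(2\alpha v)|^2\ll q^\eps\big(P^2\omega(q/r)(1+X|\beta v|)^{-2/3}+q\tau\big).$$
Since $\omega(r)\omega(q/r)\le\omega(q)$, Lemma \ref{count} delivers the acceptable bound
$$|G|^2\ll(q\tau)^\eps X^2\big(\omega(q)\tau^{-2/3}+P^{-1}+q\tau P^{-2}\big).$$

Suppose next that $q\tau>P^{3/2}$. We now apply Cauchy's inequality in $x$ and $y+z$, and use the classical identity
$$y^3+z^3-y'^3-z'^3=3(y+z)(y'-y)(z-y')\qquad(y+z=y'+z').$$
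This expression vanishes $O(P^2)$ times and takes each other value $O(P^\eps)$ times. Hence
$$|G|^2\ll P^5+P^{2+\eps}\sum_{1\le v\le4X}|u(\alpha v)|\ll P^5+P^{2+\eps}(X\Sigma)^{1/2},$$
where $\Sigma=\sum_{x,x'\le P}\min(X,\|\alpha(x^3-x'^3)\|^{-1})$. It suffices to show that $\Sigma\ll XP^{1+\eps}$.

When $q\tau>P^2$, this follows from the divisor bound and \eqref{minsum}. When $q\tau\le P^2$, we have $|\beta|X\le1/(2q)$. Each term with $q\nmid x^3-x'^3$ is then at most $2q$, so these terms contribute $O(P^4)=O(XP)$. By Lemma \ref{count} the others contribute $O\big(XP^\eps(P+P^2(q\tau)^{-2/3})\big)=O(XP^{1+\eps})$, as $\omega(q)\le q^{-2/3}$.
\end{proof}

\section{Minor arc estimate}\label{sec4}

Fix a smooth even function $\psi$ which equals $1$ on $[-3,3]$ and vanishes outside $[-4,4]$. We split $\psi(x/X)e(\alpha x^2)$ into pieces on which the multiplicity of $x\mapsto x^2$, modulo $q$ and in short intervals, is under control.

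With the notation \eqref{approx}, let $T$ be the power of $4$ with $T\le\tau<4T$. For $E=1,2,4,\dots,T^{1/2}$ put $\psi_E(y)=\psi(Ey)-\psi(2Ey)$, omitting the second term when $E=T^{1/2}$. Let $q_2$ be the largest integer whose square divides $q$. For $d\mid q_2$ define
\begin{equation}\label{piece}
c(x)=\mathbf 1_{(x,q_2)=d}\,\psi_E(x/X)e(\alpha x^2),\qquad r=q/d,\qquad U=\frac{EX}{rT}.
\end{equation}
These $O(P^\eps)$ pieces add up to $\psi(x/X)e(\alpha x^2)$. Note that $U\ge1/2$ and $d\mid r$.

\begin{lem}\label{chirp}
The sum $\widehat c(\theta)=\sum_xc(x)e(-\theta x)$ is $O(X^{1+\eps}(qT)^{-1/2})$, and it is $O(X^{-1})$ when $\|r\theta\|>P^\eps/U$. Moreover, for fixed $q,T,d,E$ and any complex numbers $b(x)$,
\begin{equation}\label{bessel}
\sum_{a=1}^q\int_{|\beta|\le4TX^{-2}}\Big|\sum_xb(x)c(x)\Big|^2d\beta\ll dEX^{\eps-1}\sum_x|b(x)|^2.
\end{equation}
\end{lem}

\begin{proof}
The function $\chi(x)=\mathbf 1_{(x,q_2)=d}\,e(ax^2/q)$ has period $r$. Write $\chi(x)=\sum_{j\bmod r}\widehat\chi(j)e(jx/r)$. By M\"obius inversion, $q\widehat\chi(j)$ is a signed sum of $O(q^\eps)$ sums over the multiples of some $d'\mid q_2$ modulo $q$. Each of these is either zero or $d'$ times a quadratic Gauss sum modulo $q/d'^2$. Thus $\widehat\chi(j)\ll q^{\eps-1/2}$. Poisson summation gives
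$$\widehat c(\theta)=\sum_{j\in\mathbb Z}\widehat\chi(j)\int_{\mathbb R}\psi_E(y/X)e\big(\beta y^2+(j/r-\theta)y\big)\,dy.$$
By the second derivative test and integration by parts, the integral here is $O\big(XT^{-1/2}(1+U|j-r\theta|)^{-C}\big)$ for every fixed $C$. This proves the assertions on $\widehat c$.

Majorise the range of $\beta$ in \eqref{bessel} by a Fej\'er kernel. The left side is then $O(qTX^{-2}\sum|b(x)b(x')|)$, where $x,x'$ run over the support of $c$ subject to $q\mid x^2-x'^2$ and $|x^2-x'^2|\le X^2/T$. Fix $x$. A prime dividing $x/d$ divides $q/d^2$ at most once, so $x'$ lies in $O(q^\eps)$ classes modulo $r$. Also $x'$ lies in two intervals of length $O(EX/T)$. For $E<T^{1/2}$ this holds because $|x|\gg X/E$, and for $E=T^{1/2}$ because $|x'|\le4X/E$. So there are $O(X^\eps U)$ choices for $x'$. Since $qTX^{-2}U=dE/X$, the bound \eqref{bessel} follows.
\end{proof}

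We next show that the large values of $h$ cannot concentrate on many of the sets supporting the functions $\widehat c$.

\begin{lem}\label{spectrum}
Let $\grE\subseteq[0,1)$ have measure $\mu>0$, and suppose that $|h|\ge BP^{1/2}$ on $\grE$. Let $U\le X^2$ be a positive integer and let $\lambda\ge4\mu/U$. Suppose that there are $J$ positive integers $r\le2X$ for which
$$\mes\{\theta\in\grE:\ \|r\theta\|\le1/(4U)\}\ge\lambda.$$
Then
$$JU\lambda^3\ll P^\eps\big(\mu^2B^{-2}+\mu^{3/2}B^{-1}P^{-1/2}\big).$$
\end{lem}

\begin{proof}
We may suppose that $J\ge1$, so that $\lambda\le\mu$. The Fej\'er kernel $\mathcal F(\theta)=\sum_{|j|<U}(1-|j|/U)e(j\theta)$ is non-negative, and is at least $U/2$ when $\|\theta\|\le1/(4U)$. Put
$$\Omega(\theta)=\sum_r\big(\mathcal F(r\theta)-1\big)=\sum_{v\ne0}c_ve(v\theta).$$
Then $0\le c_v\ll P^\eps$ and $\sum c_v\le JU$, while $\int_\grE\Omega\ge J(U\lambda/2-\mu)\ge JU\lambda/4$. Schwarz's inequality and Parseval's identity give
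\begin{equation}\label{pars}
JU\lambda^2\ll P^\eps\mu.
\end{equation}
A non-zero integer is a difference of two cubes of integers in $[1,P]$ in $O(P^\eps)$ ways. Inserting the weight $|h|^2$, we therefore also have
$$(JU\lambda)^2\ll\frac\mu{B^2P}\int|h|^2\Omega^2\ll\frac{\mu P^\eps}{B^2P}\big(PJU+(JU)^2\big).$$
If $\lambda^2>\mu B^{-2}P^{2\eps-1}$, the last term is absorbed by the left side. Then $JU\lambda^2\ll P^\eps\mu B^{-2}$, and we multiply by $\lambda\le\mu$. Otherwise we multiply \eqref{pars} by $\lambda\le\mu^{1/2}B^{-1}P^{\eps-1/2}$.
\end{proof}

\begin{prop}\label{values}
When $P^{0.249}\le W\le X$, one has
$$\mes\{\alpha\in[0,1):\ |g(\alpha)|\ge X/W\}\ll X^{\eps-2}\big(W^{4.9}+W^4P^{0.2481}\big).$$
\end{prop}

\begin{proof}
Let $\Phi=uh^2$, so that $\Phi(\theta)=\sum s_3(x)e(\theta x)$. For $\grE=\grE(A,B)$ put
$$b(x)=\int_\grE\Phi(\theta)e(-\theta x)\,d\theta,\qquad g_\grE(\alpha)=\sum_xb(x)\psi(x/X)e(\alpha x^2).$$
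Then $g$ is the sum of the $O(\log^2P)$ functions $g_\grE$. It therefore suffices to bound the measure of the set $\mathfrak L$ on which $|g_\grE|\ge XP^{-\eps}/W$. Define $\mu$ and $K$ as in Proposition \ref{cubic}, and put $\Lambda=AB^2$. Thus $\Phi\ll\Lambda X^{1/2}$ on $\grE$, and $K=\Lambda^2\mu$.

By Parseval's identity, $\sum|b(x)|^2\ll XK$. The divisor bound for $x^2-x'^2$ gives the familiar estimate
\begin{equation}\label{fourth}
\int|g_\grE|^4\ll X^\eps\Big(\sum|b(x)|^2\Big)^2\ll X^{2+\eps}K^2.
\end{equation}
So $\mes\mathfrak L\ll X^{\eps-2}W^4K^2$, and we may assume that $K^2>W^{9/10}$. Then $K>P^{1/10}$, so Proposition \ref{cubic} applies. In particular $W\le P$.

For each $\alpha\in\mathfrak L$, one of the pieces \eqref{piece} satisfies
$$\Big|\int_\grE\Phi(\theta)\widehat c(\theta)\,d\theta\Big|=\Big|\sum_xb(x)c(x)\Big|\gg XP^{-\eps}/W.$$
At the cost of a power of $\log P$, we may fix $T$ and $E$, and confine $d$ and $r$ to dyadic ranges. Then $dE\asymp\Delta$ and $U_0\le U\le2U_0$ for fixed numbers $\Delta,U_0\gg1$, and $qT\asymp\Delta X/U_0$. Put
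$$\Theta_r=\{\theta\in\grE:\ \|r\theta\|\le P^\eps/U_0\}.$$
By Lemma \ref{chirp}, the part of the integral outside $\Theta_r$ is $O(1)$. Hence
\begin{equation}\label{local}
XP^{-\eps}/W\ll\Big|\int_{\Theta_r}\Phi(\theta)\widehat c(\theta)\,d\theta\Big|\ll X^{1+\eps}\Lambda(U_0/\Delta)^{1/2}\mes\Theta_r.
\end{equation}
At the cost of another logarithm we may thus suppose that $\lambda\le\mes\Theta_r<2\lambda$, where
\begin{equation}\label{Delta}
\Delta\ll P^\eps U_0(W\Lambda\lambda)^2.
\end{equation}

Let $J$ be the number of values of $r$ that occur. For each of them there are $O(P^\eps)$ choices of $d\mid r$, and then $q=dr$ is determined. Apply \eqref{bessel} to the Fourier coefficients of $\Phi\mathbf 1_{\Theta_r}$, whose squared moduli have sum $O(X\Lambda^2\lambda)$. The first inequality in \eqref{local}, followed by \eqref{Delta}, shows that the $\alpha$ under consideration have measure
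\begin{equation}\label{meas}
\ll X^{\eps-2}W^2\Delta\Lambda^2J\lambda\ll X^{\eps-2}W^4\Lambda^4JU_0\lambda^3.
\end{equation}

It remains to check that Lemma \ref{spectrum} applies. By \eqref{c1} we have $\Lambda/K\gg P^{-\eps}K^{7/3}\ge P^{-\eps}W^{21/20}$. Hence \eqref{Delta} gives
$$U_0\lambda\gg\frac{P^{-\eps}}{W\Lambda}=\frac{P^{-\eps}\Lambda\mu}{WK}\gg P^{-\eps}W^{1/20}\mu\gg P^{1/100}\mu.$$
As $\lambda\le\mu$, it also follows that $U_0\gg P^{1/100}$. We may therefore use the lemma with $\lfloor P^{-\eps}U_0/4\rfloor$ in place of $U$. The right side of \eqref{meas} is then
$$\ll X^{\eps-2}W^4\Big(K^2B^{-2}+\big(A^8B^{14}\mu^3P^{-1}\big)^{1/2}\Big)\ll X^{\eps-2}W^4P^{(7t-18)/72},$$
by \eqref{c1} and \eqref{c2}. Finally, $(7t-18)/72=(7\sqrt{17}-11)/72<0.2481$.
\end{proof}

\section{The asymptotic formulae}\label{sec5}

\begin{prop}\label{moments}
There is a $\delta>0$ such that, when $\eta$ is sufficiently small and $L>0$,
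$$\int_{\hgt(\alpha)>L}|g|^5\ll X^3\big(L^{-1/4}+P^{-\delta}\big),\qquad
\int_{\hgt(\alpha)>L}|f|^9\ll X^7\big(L^{-1/4}+P^{-\delta}\big).$$
In particular, $\int|g|^5\ll X^3$.
\end{prop}

\begin{proof}
On the set where $|g|>XP^{-0.249}$, the first term in Proposition \ref{weyl} dominates. Inserting the factor $(q\tau/L)^{1/4}$, we see that this set contributes
$$\ll X^3L^{-1/4}\sum_{q\ge1}q^{5/4+\eps}\omega(q)^{5/2}\int_1^\infty\tau^{-17/12+\eps}\,d\tau\ll X^3L^{-1/4}.$$
The series converges because its term at $q=jq_3^3$ is at most $(jq_3)^{3\eps-5/4}$. By Proposition \ref{values} and a dyadic dissection, the complementary set contributes
$$\ll1+X^{3+\eps}\big(P^{-0.0249}+P^{0.2481-0.249}\big)\ll X^3P^{-\delta}.$$
Taking $L=1/2$ gives the bound for the complete moment.

The set where $|f|>XP^{-0.249}$ is treated in the same way, using $|f|\le X$ for the four extra factors. Hua's lemma and Schwarz's inequality give $\sum r_3(x)^2\ll P^{7/2+\eps}$. As in \eqref{fourth}, it follows that $\int|f|^4\ll X^2P^{1+\eps}$. The complementary set therefore contributes $O(X^7P^{1-1.245+\eps})$ to the ninth moment.
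\end{proof}

Let $\mathfrak M(L)$ be the set of $\alpha\in[0,1)$ with $|q\alpha-a|\le L/n$ for some coprime $a,q$ satisfying $0\le a\le q\le L$. Outside this set one has $\hgt(\alpha)>L$. For $s\ge5$, Pliego \cite[Propositions 3 and 5]{Pl1} proves that
\begin{align*}
\int_{\mathfrak M(P^{1/2})}f(\alpha)^se(-\alpha n)\,d\alpha&=\big(C_s\mathfrak S(n)+O(n^{-\delta})\big)n^{s/2-1},\\
\int_{\mathfrak M((\log P)^{1/5})}g(\alpha)^se(-\alpha n)\,d\alpha&=\big(C_s\rho(1/\eta)^{2s}\mathfrak S(n)+O((\log n)^{-\delta})\big)n^{s/2-1}.
\end{align*}
He also proves that $\mathfrak S(n)\asymp1$ for $k=2$ and $s\ge5$; see \cite[Lemma 4.2 and Proposition 2]{Pl1}. By orthogonality, the corresponding integrals over $[0,1)$ are $R(n)$ and $R_\eta(n)$. Since $n^{s/2-1}=X^{s-2}$, Theorems \ref{thm1} and \ref{thm2} follow from Proposition \ref{moments} and the trivial bounds $|f|,|g|\le X$.

\section{Lower bound for $r(n)$}\label{sec6}

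We follow the truncation argument of \cite[\S8]{Pl1}. Put $\nu_0=(t+2)/108=(3+\sqrt{17})/108$. Summing the first bound in \eqref{c2} over the sets $\grE(A,B)$ gives
$$\sum_xs_3(x)^2=\int|uh^2|^2\ll X^{1+\nu_0+\eps}.$$
Let $\nu>\nu_0$, and take $\eta$ small enough. Then the sum of $s_3(x)$ over the $x$ with $s_3(x)>X^\nu$ is $O(X^{1-\delta})$ for some $\delta>0$. When $s\ge6$, the representations in which such an $x$ occurs contribute to $R_\eta(n)$ an amount
$$\ll X^{1-\delta}\int|g|^{s-1}\ll X^{s-2-\delta},$$
by Proposition \ref{moments}. By Theorem \ref{thm1}, the other representations have total weight $\gg X^{s-2}$. Each has weight at most $X^{s\nu}$. Hence $r(n)\gg X^{s-2-s\nu}=n^{(1-\nu)s/2-1}$, which is Theorem \ref{thm3}.

\end{document}
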